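\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newtheorem*{que}{Question}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\newtheorem*{thc}{Theorem C}

\def\CC{\mathbb C}
\def\DD{\mathbb D}
\def\PP{\mathbb P}
\def\bF{\mathbf F}
\def\bG{\mathbf G}
\def\bH{\mathbf H}
\def\bc{\mathbf c}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Entire solutions of the Fermat equation of degree six]{Entire Solutions of the Fermat Equation $f^6+g^6+h^6=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no three non-constant entire functions satisfy
$$f^6+g^6+h^6=1.$$
Hence the equation $f^n+g^n+h^n=1$ has non-constant entire solutions exactly when $n\le5$. More generally, we show that equality never occurs in Toda's bound for three-term Fermat equations with small coefficients. It follows that $z$ is not a sum of three sixth powers of entire functions.
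\end{abstract}
\maketitle

\section{Introduction and main results}

The reader is assumed to know Nevanlinna theory and Ahlfors' theory of covering surfaces, as presented in \cite{HaymanBook}. We write $D(z,r)$ for an open disc and $\DD=D(0,1)$.

We consider the Fermat equation
\begin{equation}\label{fermat}
f^n+g^n+h^n=1
\end{equation}
for entire functions. The following question goes back to Hayman's work on Waring's problem for analytic functions \cite{Hayman}. It is one of the research questions of Gundersen \cite{Gundersen}.

\begin{que}
Do there exist non-constant entire functions $f,g,h$ with $f^6+g^6+h^6=1$?
\end{que}

Every other exponent is covered by the next result; see the survey \cite{GH}. Its first part is contained in \cite{Toda,Green,Hayman}, and the example for $n=5$ is due to Gundersen and Tohge \cite{GT}.

\begin{tha}
Equation \eqref{fermat} has no solution in non-constant entire functions if $n\ge7$. It has such solutions if $n\le5$.
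\end{tha}

Toda \cite{Toda} allowed different exponents and moving coefficients. Given entire functions $f_1,f_2,f_3$, we call a meromorphic function $a$ \emph{small} if $T(r,a)=o(\max_jT(r,f_j))$ as $r\to\infty$ outside a set of finite logarithmic measure. For three terms his bound takes the following form.

\begin{thb}
Let $f_1,f_2,f_3$ be entire functions, not all polynomials, and let $a_1,a_2,a_3$ be small. If
\begin{equation}\label{toda}
a_1f_1^{n_1}+a_2f_2^{n_2}+a_3f_3^{n_3}=1
\end{equation}
and the three terms are linearly independent over $\CC$, then $1/n_1+1/n_2+1/n_3\ge1/2$.
\end{thb}

The exponent $n=6$ is a case of equality, so Cartan's second main theorem gives no contradiction. Ishizaki \cite{Ishizaki} obtained a differential equation from it instead.

\begin{thc}
If transcendental entire functions satisfy $f^6+g^6+h^6=1$, then the Wronskian of $f^6,g^6,h^6$ equals $\gamma\,(fgh)^4$ for a small function $\gamma$.
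\end{thc}

Gundersen, Ishizaki and Kimura \cite{GIK} extended Theorem C to more summands. A negative answer to the Question, by means of jet differentials, was announced in a preprint of Ng and Yeung \cite{NY}. As far as we know that preprint has not been published, and the later paper \cite{GIK} still treats the case $n=6$ as open. We make no use of it. Our first result answers the Question.

\begin{theorem}\label{thm:six}
Let $f,g,h$ be entire functions with $f^6+g^6+h^6=1$. Then either all three are constant, or one of them is a sixth root of unity and the sixth powers of the other two add up to zero.
\end{theorem}

Thus \eqref{fermat} has a solution in non-constant entire functions if and only if $n\le5$. It also follows that every entire curve in $\PP^2$ which omits the Fermat sextic lies in a line. Green \cite{Green} proved this for the Fermat curves of degree at least $7$.

We obtain Theorem \ref{thm:six} from a result on the general equation \eqref{toda}, for which we know of no earlier proof or announcement.

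\begin{theorem}\label{thm:main}
Under the hypotheses of Theorem B,
$$\frac1{n_1}+\frac1{n_2}+\frac1{n_3}>\frac12 .$$
\end{theorem}

Hayman \cite{Hayman} showed that if $z$ is a sum of $k\ge2$ entire $n$-th powers, then $k^2-k\ge n$. For $n=6$ this leaves $k=3$ undecided.

\begin{corollary}\label{cor}
There are no entire functions $f,g,h$ with $f^6+g^6+h^6=z$.
\end{corollary}

For a holomorphic curve $\bc$ in $\PP^N$, given locally by a zero-free vector function $x$, let $\bc^\#=|x\wedge x'|/|x|^2$ be its Fubini--Study derivative. For $N=1$ this is the spherical derivative. The proof of Theorem \ref{thm:main} reduces it to the following special case.

\begin{theorem}\label{thm:model}
Let $1/n_1+1/n_2+1/n_3=1/2$, and let $h_1,h_2,h_3$ be entire functions with $h_1^{n_1}+h_2^{n_2}+h_3^{n_3}=1$. If the curve $(h_1^{n_1}:h_2^{n_2}:h_3^{n_3})$ has bounded Fubini--Study derivative, then $h_1^{n_1},h_2^{n_2},h_3^{n_3}$ are linearly dependent.
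\end{theorem}

This two-step plan resembles the proof of Br\"uck's conjecture by Zhao, Zhang, Yang and Liao \cite{ZZYL}. They apply Zalcman's lemma to the exponent in $g'=e^\varphi g+1$ rather than to the unknown function. This produces a model equation on large discs, and a separate estimate shows that the solution grows too slowly on those discs to satisfy the model.

In our problem a direct rescaling of the solution gives nothing, because the limit may be one of the trivial solutions in Theorem \ref{thm:six}. The part of the exponent is played by
$$\Psi=-\frac{(a_1f_1^{n_1})'}{(a_2f_2^{n_2})'}.$$
Equality in Toda's bound forces $\Psi$ to be a covering of the sphere branched only over $0,\infty,1$, apart from a sparse set of defects. We rescale $\Psi$ away from the defects, and the limit is then a non-trivial solution with bounded derivative. On suitable discs of radius $R$ the logarithm of such a solution is $O(R\log R)$, while the equation of Theorem C requires a size of about $R^{3/2}$.

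Some ingredients are borrowed. The idea of choosing a rescaling by an area count, so that its limit does not degenerate, is found in Duval \cite{Duval}. The use of Harnack's inequality in Section 3 follows proofs of the Clunie--Hayman theorem; see \cite{CH,BE}.

\section{Preliminary lemmas}

\begin{lemma}[Zalcman, Brody \cite{Zalcman,Brody}]\label{lem:zalcman}
Let $\bc_m:\DD\to\PP^N$ be holomorphic, and suppose that $\bc_m^\#\to\infty$ along a sequence of points tending to $w_0\in\DD$. After passing to a subsequence, there are $w_m\to w_0$ and $\rho_m\to0^+$ such that $\bc_m(w_m+\rho_m\zeta)$ converges locally uniformly in $\CC$ to a non-constant curve $\bc$ with $\bc^\#\le1$.
\end{lemma}

Let $\Psi$ be a non-constant meromorphic function in $\CC$. An \emph{island} over a disc $B$ of the sphere is a bounded component of $\Psi^{-1}(B)$. It is mapped properly onto $B$. We say that it lies in $D(0,\rho)$ if its closure does. Put
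$$A(\rho)=\frac1\pi\int_{D(0,\rho)}(\Psi^\#)^2,\qquad L(\rho)=\int_{|z|=\rho}\Psi^\#\,|dz| .$$
Recall that $T_0(r):=\int_1^rA(\rho)\,d\rho/\rho=T(r,\Psi)+O(1)$.

\begin{lemma}[Ahlfors {\cite[Chapter 5]{HaymanBook}}, Miles \cite{Miles}]\label{lem:ahlfors}
Given three discs of the sphere with disjoint closures, there is a constant $c$ such that the total number of islands over them which lie in $D(0,\rho)$ is at least $A(\rho)-cL(\rho)$. Moreover,
$$\int_1^rL(\rho)\,\frac{d\rho}\rho=o(T(r,\Psi))$$
outside a set of finite logarithmic measure.
\end{lemma}

For the second assertion, note that $L^2\le2\pi^2\rho A'$. By the Cauchy--Schwarz inequality the square of the integral is at most $2\pi^2T_0(r)\log(A(r)/A(1))$. Finally, $A=rT_0'\le T_0^2$ outside a set of finite logarithmic measure.

For a closed discrete set $E\subset\CC$, let $n(\rho,E)$ be the number of its points in $D(0,\rho)$, and let $N(r,E)=\int_1^rn(\rho,E)\,d\rho/\rho$. The next lemma is the classical computation behind the metric proof of the second main theorem.

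\begin{lemma}\label{lem:area}
Let $E\subset\CC$ be closed and discrete, with at least two points. Let $\lambda$ be the density of the hyperbolic metric of curvature $-1$ on $\CC\setminus E$. Then, outside a set of finite measure,
$$T_\lambda(r):=\frac1{2\pi}\int_1^r\frac{d\rho}{\rho}\int_{D(0,\rho)}\lambda^2\le2N(r,E)+O(\log r).$$
\end{lemma}

\begin{proof}
Near $a\in E$ we have $\log\lambda=-\log|z-a|-\log\log(1/|z-a|)+O(1)$. Hence $\Delta\log\lambda=\lambda^2-2\pi\sum_{a\in E}\delta_a$, and Jensen's formula gives
$$T_\lambda(r)=N(r,E)+\frac1{2\pi}\int_0^{2\pi}\log\lambda(re^{i\theta})\,d\theta+O(1).$$
Put $\alpha(r)=rT_\lambda'(r)$. Outside a set of finite measure, $\alpha'\le\alpha^2$ and $T_\lambda'\le T_\lambda^2$. For such $r$, by concavity of the logarithm, the mean of $\log\lambda$ is at most
$$\tfrac12\log(\alpha'(r)/r)\le\log r+2\log T_\lambda(r).$$
The lemma follows.
\end{proof}

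\begin{lemma}\label{lem:wronskian}
Let $F_j=a_jf_j^{n_j}$, $j=1,2,3$, be linearly independent with sum $1$, where $f_j$ is entire, $a_j$ is meromorphic and $\sum1/n_j\le1/2$. Let $W$ be the Wronskian of $F_1,F_2,F_3$, and put
$$\gamma=\frac{W}{f_1^{n_1-2}f_2^{n_2-2}f_3^{n_3-2}} .$$
Then $\gamma\not\equiv0$, and $\gamma$ is holomorphic wherever all the $a_j$ are. Further,
\begin{gather}
W=\pm(F_j'F_l''-F_j''F_l')\qquad(j\ne l),\label{W}\\
\ord_z\gamma\ge\sum_j(\ord_za_j+2\ord_zf_j)-3\qquad(z\in\CC),\label{ord}\\
|\gamma|\le\Lambda\,\frac{\prod_j|F_j|^{2/n_j}}{\max_j|F_j|}\le3\Lambda,\label{size}
\end{gather}
where $\Lambda=\prod_j|a_j|^{1-2/n_j}\sum_{j\ne l}|F_j'/F_j|\,|F_l''/F_l|$.
\end{lemma}

\begin{proof}
Note that $n_j\ge3$. Linear independence gives $W\not\equiv0$. Where $a_j$ is holomorphic, the $j$-th column of $W$ is divisible by $f_j^{n_j-2}$. Any column may be replaced by the sum of all three, and this gives \eqref{W}. The poles of $W/(F_1F_2F_3)$ have order at most $3$, which is \eqref{ord}. For \eqref{size}, apply \eqref{W} to the two functions $F_j,F_l$ of smallest modulus, and use $\max_j|F_j|\ge1/3$.
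\end{proof}

For the rest of this section, fix $n_1,n_2,n_3$ with $\sum1/n_j=1/2$. We call a triple $\bG=(G_1,G_2,G_3)$ of holomorphic functions in a domain \emph{admissible} if $G_1+G_2+G_3=1$ and, for each $j$, either $G_j\equiv0$ or every zero of $G_j$ has multiplicity divisible by $n_j$. We write $[\bG]=(G_1:G_2:G_3)$ for the associated curve in $\PP^2$. It omits the line $\ell_0=\{x_1+x_2+x_3=0\}$. We also put $\ell_j=\{x_j=0\}$.

We shall use a standard consequence of the second main theorem: if all the $b_i$-points of a non-constant meromorphic function in $\CC$ have multiplicity at least $k_i$, for distinct values $b_i$, then
\begin{equation}\label{ram}
\sum_i(1-1/k_i)\le2 .
\end{equation}
For an omitted value one may take $k_i=\infty$.

\begin{lemma}\label{lem:limit}
Let $\bG_m$ be admissible in domains which exhaust $\CC$. If $[\bG_m]$ converges locally uniformly to a non-constant curve, then $\bG_m$ converges locally uniformly to an admissible triple in $\CC$.
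\end{lemma}

\begin{proof}
By Hurwitz's theorem the limit curve either lies in $\ell_0$ or omits $\ell_0$. In the first case it is a non-constant map into a sphere which, again by Hurwitz's theorem, takes the value $\ell_0\cap\ell_j$ only with multiplicities divisible by $n_j$. This contradicts \eqref{ram}, because $\sum(1-1/n_j)=5/2$. So the limit omits $\ell_0$, and the affine coordinates $x_j/(x_1+x_2+x_3)$ converge. These are the components of $\bG_m$. The limit is admissible by Hurwitz's theorem.
\end{proof}

\begin{lemma}\label{lem:dependent}
Let $\bH$ be a non-constant admissible triple in $\CC$ with linearly dependent components. Then one component is identically $1$. Consequently, if $H_1'+\psi H_2'=0$ for a meromorphic function $\psi$, then $\psi\equiv0$ or $\psi\equiv1$.
\end{lemma}

\begin{proof}
The image of $\bH$ lies in an affine line. Thus $H_j=\alpha_j+\beta_j\phi$ with $\phi$ entire and non-constant, $\sum\alpha_j=1$ and $\sum\beta_j=0$. If $\beta_j\ne0$, then $\phi$ takes the value $-\alpha_j/\beta_j$ only with multiplicity at least $3$. By \eqref{ram} an entire function has at most one such finite value. Hence the non-constant components are proportional to each other, and their sum is $0$. There are at least two of them, and there cannot be three. So the remaining component is $1$.

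If $H_1\equiv1$, the relation gives $\psi\equiv0$. If $H_3\equiv1$, it gives $\psi\equiv1$. If $H_2\equiv1$, it is impossible.
\end{proof}

\begin{lemma}\label{lem:infinity}
There are constants $K$ and $C$ such that every admissible triple in a disc $D(z,R)$ with $|\bG|>K$ throughout the disc satisfies $[\bG]^\#(z)\le C/R$.
\end{lemma}

\begin{proof}
Otherwise there are admissible triples in $\DD$ with $|\bG_m|>m$ and $[\bG_m]^\#(0)>m$. By Lemmas \ref{lem:zalcman} and \ref{lem:limit}, suitable rescalings of the $\bG_m$ converge to a finite triple. This is absurd.
\end{proof}

Put $e_1=0$, $e_2=\infty$ and $e_3=1$. Move these points by a M\"obius transformation to three equally spaced points on the equator, take the open caps of angular radius $100^\circ$ about them, and move back. We obtain discs $B_1,B_2,B_3$ of the sphere with the following properties:
\begin{itemize}
\item $e_j\in B_j$, and $e_l\notin\overline{B_j}$ for $l\ne j$;
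\item the three discs cover the sphere and have a common point;
\item each intersection $B_j\cap B_l$ is connected.
\end{itemize}
Let $M_j$ be a M\"obius transformation of $B_j$ onto $\DD$ with $M_j(e_j)=0$.

\begin{lemma}\label{lem:island}
Fix $j$ and an integer $d\ge1$. Consider the admissible triples $\bG$ in $\DD$ such that $G_l$ has no zeros for $l\ne j$ and
$$-G_1'(w)/G_2'(w)=M_j^{-1}(w^d).$$
Then the curves $[\bG]$ form a normal family in $\DD$.
\end{lemma}

\begin{proof}
Suppose that the family is not normal at a point $w_0\ne0$. Lemmas \ref{lem:zalcman} and \ref{lem:limit} give a non-constant admissible triple $\bH$ in $\CC$ with $H_1'+bH_2'=0$, where $b=M_j^{-1}(w_0^d)\notin\{0,\infty,1\}$. Then $H_1+bH_2$ is a constant multiple of $H_1+H_2+H_3$. So the components are linearly dependent, and this contradicts Lemma \ref{lem:dependent}.

Hence every sequence in the family has a subsequence converging in $\DD\setminus\{0\}$ to a curve $\bc$. The line $\ell_0$ and the two lines $\ell_l$, $l\ne j$, are omitted by all the curves and have no common point. One of them, say $\ell$, does not contain $\bc$, so $\bc$ omits $\ell$ by Hurwitz's theorem. In affine coordinates on $\PP^2\setminus\ell$ the curves are holomorphic in $\DD$ and converge uniformly on $|w|=1/2$. By the maximum principle they converge in $|w|\le1/2$.
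\end{proof}

\section{Proof of Theorem \ref{thm:model}}

Put $H_j=h_j^{n_j}$ and $\bH=(H_1,H_2,H_3)$, and suppose that the components are linearly independent. In this section $C$ denotes constants which depend only on $\bH$. The function
$$u=\log\bigl(\sqrt3\,|\bH|\bigr)$$
is non-negative and unbounded, and $\Delta u=2([\bH]^\#)^2$ is bounded. Hence the $H_j$ have order at most $2$.

Let $\gamma$ be the function of Lemma \ref{lem:wronskian}, with $f_j=h_j$ and $a_j=1$. It is entire, and \eqref{size} gives $m(r,\gamma)=O(\log r)$. Therefore $\gamma$ is a non-zero polynomial. We shall find points $z_m\to\infty$ with $\gamma(z_m)\to0$.

\smallskip\noindent\emph{Step 1: the growth of $u$.}
Take $K>|\bH(0)|$ as in Lemma \ref{lem:infinity}, and let $\delta(z)$ be the distance from $z$ to the set $\{|\bH|\le K\}$. That lemma and the hypothesis give
\begin{equation}\label{decay}
[\bH]^\#(z)\le\frac{C}{1+\delta(z)} .
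\end{equation}
The curve $[\bH]$ is uniformly continuous, and $1/|\bH|$ is its composition with the continuous function $|x_1+x_2+x_3|/|x|$ on $\PP^2$. So there is $\eta\in(0,1)$ such that $u\le C$ wherever $\delta\le\eta$. We claim that
\begin{equation}\label{growth}
u(z)\le C(1+\delta(z))\log(2+\delta(z))\qquad(z\in\CC).
\end{equation}

Let $R=\delta(z_0)>\eta$, and let $U$ be the harmonic function in $D=D(z_0,R)$ with boundary values $u$. Then $0\le u\le U$ in $D$. Write $s=|z-z_0|$ and
$$v(z)=-\log\Bigl(1-\frac{s^2}{(R+1)^2}\Bigr).$$
In $\overline D$ we have $0\le v\le\log(R+1)$ and $\Delta v\ge(R+1-s)^{-2}$. Since $\delta(z)\ge R-s$, it follows from \eqref{decay} that $u-Cv$ is superharmonic in $D$ for a suitable $C$. The minimum principle gives
$$U\le u+C\log(R+1)\quad\text{in }D.$$
The circle $\partial D$ contains a point $z_1$ with $\delta(z_1)=0$. Let $z_2$ be the point of the segment $[z_0,z_1]$ at distance $\eta$ from $z_1$. Then $u(z_2)\le C$, and Harnack's inequality yields
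$$u(z_0)\le U(z_0)\le\frac{2R}{\eta}\,U(z_2)\le CR\bigl(1+\log(R+1)\bigr).$$
This proves \eqref{growth}.

\smallskip\noindent\emph{Step 2: the size of $\gamma$.}
As $u$ is unbounded, \eqref{growth} shows that there are points $z_m$ with $R_m=\delta(z_m)\to\infty$. Since $\delta(0)=0$, we have $z_m\to\infty$. After passing to a subsequence and renumbering the indices, we may assume that $|H_3(z_m)|=\max_j|H_j(z_m)|$.

By \eqref{decay} there is $c\in(0,1/2)$ such that $|H_1/H_3|\le2$ and $|H_2/H_3|\le2$ in $D(z_m,cR_m)$. In this disc $|H_3|\ge1/5$, so $H_3=e^{\phi}$ with $\phi$ holomorphic. By \eqref{growth}, $|\operatorname{Re}\phi|\le CR_m\log R_m$ there. The functions $y_j=h_je^{-\phi/n_j}$, $j=1,2$, have modulus at most $2$. Cauchy's estimates, and their analogue for the real part, show that at the point $z_m$
\begin{equation}\label{cauchy}
y_j'=O(R_m^{-1}),\qquad y_j''=O(R_m^{-2}),\qquad|\phi'|+R_m|\phi''|=O(\log R_m).
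\end{equation}

The Wronskian of $H_1,H_2,H_3$ equals that of $H_1,H_2,1$. Hence it is $e^{3\phi}$ times the Wronskian of $y_1^{n_1},y_2^{n_2},e^{-\phi}$. Since $\sum(1-2/n_j)=2$, we also have
$$\prod_j|h_j|^{n_j-2}=|y_1|^{n_1-2}|y_2|^{n_2-2}|e^{2\phi}| .$$
The exponential factors cancel in $\gamma$, and $|\gamma|$ is the modulus of the determinant of
$$
\begin{pmatrix}
y_1^2&y_2^2&1\\
n_1y_1y_1'&n_2y_2y_2'&-\phi'\\
n_1(n_1-1)y_1'^2+n_1y_1y_1''&n_2(n_2-1)y_2'^2+n_2y_2y_2''&\phi'^2-\phi''
\end{pmatrix}.
$$
Every term of this determinant takes an entry of the second or third row from one of the first two columns. By \eqref{cauchy},
$$|\gamma(z_m)|\le C\,\frac{(\log R_m)^2}{R_m}\to0 .$$
This is impossible for a non-zero polynomial, and the theorem is proved. \qed

\section{Proof of Theorem \ref{thm:main}}

Suppose that $\sum1/n_j\le1/2$. Put $F_j=a_jf_j^{n_j}$, $\bF=(F_1,F_2,F_3)$ and
$$T(r)=\frac1{2\pi}\int_0^{2\pi}\log\max_j|F_j(re^{i\theta})|\,d\theta .$$
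We write $S(r)$ for any quantity which is $o(T(r))$ outside a set of finite logarithmic measure. Outside such a set $T(r)$ is comparable with $\max_jT(r,f_j)$. Hence $T(r,a_j)=S(r)$ and $\log r=S(r)$. No $F_j$ is constant, since the three are linearly independent and have sum $1$.

\smallskip\noindent\emph{Step 1: the function $\Psi$.}
Let $\gamma$ be as in Lemma \ref{lem:wronskian}. That lemma and the lemma on the logarithmic derivative give $T(r,\gamma)=S(r)$. By Jensen's formula, the mean of $\log|F_j|$ on $|z|=r$ is $n_jN(r,1/f_j)+S(r)$, and it is at most $T(r)$. Taking logarithmic means in \eqref{size}, we obtain
$$T(r)\le2\sum_jN(r,1/f_j)+S(r),\qquad N(r,1/f_j)\le\frac{T(r)}{n_j}+S(r).$$
It follows that $\sum1/n_j=1/2$, so that all the lemmas of Section 2 apply, and that
\begin{equation}\label{zeros}
N(r,1/f_j)=\frac{T(r)}{n_j}+S(r).
\end{equation}
Since $T(r,F_j'/F_j)\le N(r,1/f_j)+S(r)$, we also have
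\begin{equation}\label{crit}
N(r,F_j/F_j')\le\frac{T(r)}{n_j}+S(r).
\end{equation}

Let $X$ be the set of zeros and poles of $\gamma,a_1,a_2,a_3$. Then $N(r,X)=S(r)$. By \eqref{ord}, the zeros of $f_j$ in $X$ contribute only $S(r)$ to \eqref{zeros}, even when counted with multiplicity. Define
$$\Psi=-F_1'/F_2' .$$
Then $\Psi-1=F_3'/F_2'$ and $\Psi'=\pm W/F_2'^2\not\equiv0$. At a point $z\notin X$ there are two possibilities.

\begin{itemize}
\item[(a)] No $f_j$ vanishes at $z$. Then $W(z)\ne0$. By \eqref{W}, no two of the $F_j'$ vanish at $z$, and $\Psi$ is unramified at $z$. Also $\Psi(z)=e_j$ if and only if $F_j'(z)=0$.
\item[(b)] Some $f_j$ vanishes at $z$. By \eqref{ord} the zero is simple and the other two functions $f_l$ do not vanish. Thus $\ord_zW=n_j-2$, and \eqref{W} shows that $F_l'(z)\ne0$ for $l\ne j$. Hence $\Psi(z)=e_j$ with multiplicity exactly $n_j-1$.
\end{itemize}

By (b) and \eqref{zeros}, the counting function of the critical points of $\Psi$ is at least
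$$\sum_j(n_j-2)\frac{T(r)}{n_j}-S(r)=2T(r)-S(r).$$
By the second main theorem it is at most $2T(r,\Psi)+S(r)$. Next, let $E_j=\Psi^{-1}(e_j)$, with each point counted once. From (a), (b), \eqref{zeros} and \eqref{crit},
\begin{equation}\label{Ej}
N(r,E_j)\le\frac{2T(r)}{n_j}+S(r).
\end{equation}
The second main theorem now gives $T(r,\Psi)\le T(r)+S(r)$. Altogether,
\begin{equation}\label{TPsi}
T(r,\Psi)=T(r)+S(r).
\end{equation}

\smallskip\noindent\emph{Step 2: regular islands.}
Call an island $V$ of $\Psi$ over $B_j$ \emph{regular} if it contains exactly one point of $E_j$ and no point of $X$. By (a) and (b), $\Psi$ has no critical point in $V$ except possibly this point. So there is a conformal map $\chi:\DD\to V$ with
\begin{equation}\label{chi}
M_j\circ\Psi\circ\chi(w)=w^d,\qquad d\in\{1,n_j-1\}.
\end{equation}
If $d=1$, then $\chi(0)$ is a zero of $F_j'/F_j$. If $d=n_j-1$, then $\chi(0)$ is a zero of $f_j$. The triple $\bF\circ\chi$ is admissible and satisfies the hypotheses of Lemma \ref{lem:island}.

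Let $p_j(\rho)$ be the number of islands over $B_j$ which lie in $D(0,\rho)$. Let $q_j(\rho)$ be the number of regular ones among them, and $t_j(\rho)$ the sum of the degrees of these regular islands. Apply Lemma \ref{lem:ahlfors} to $B_j$ and two small discs about the points $e_l$, $l\ne j$. Every island over one of the small discs contains a point of $E_l$, so
$$p_j(\rho)\ge A(\rho)-\sum_{l\ne j}n(\rho,E_l)-cL(\rho).$$
Every island over $B_j$ contains at least one point of $E_j$. Hence
$$q_j(\rho)\ge2p_j(\rho)-n(\rho,E_j)-n(\rho,X).$$
Finally, by the description of the two degrees,
$$t_j(\rho)\ge(n_j-1)q_j(\rho)-(n_j-2)\,n(\rho,F_j/F_j').$$
Integrate these three inequalities against $d\rho/\rho$ and use \eqref{crit}, \eqref{Ej} and \eqref{TPsi}. The integrals of $p_j$ and of $q_j$ are at least $2T(r)/n_j-S(r)$, and therefore
\begin{equation}\label{degree}
\int_1^rt_j(\rho)\,\frac{d\rho}\rho\ge\frac{2(n_j-1)-(n_j-2)}{n_j}\,T(r)-S(r)=T(r)-S(r).
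\end{equation}

\smallskip\noindent\emph{Step 3: the defects.}
Fix a disc $B_0\subset B_1\cap B_2\cap B_3$ and a set $Y\subset B_0$ of three points. Note that $B_0$ contains no $e_j$. A component of $\Psi^{-1}(B_0)$ which lies in a regular island will be called a \emph{cell}. By \eqref{chi}, a cell is mapped bijectively onto $B_0$.

Each point of $\Psi^{-1}(Y)$ lies in a component of $\Psi^{-1}(B_j)$ for each $j=1,2,3$. Let $E$ be the set of those points of $\Psi^{-1}(Y)$ for which at least one of these three components is not a regular island. To be sure that $E$ has at least two points, add to it the three points of $\Psi^{-1}(Y)$ in one fixed cell.

For $b\in Y$, the regular islands over $B_j$ which lie in $D(0,\rho)$ contain exactly $t_j(\rho)$ of the $b$-points of $\Psi$. The first main theorem, \eqref{TPsi} and \eqref{degree} thus give
$$N(r,E)=S(r).$$
Let $\lambda$ be the hyperbolic density of $\Omega=\CC\setminus E$. By Lemma \ref{lem:area}, $T_\lambda(r)=S(r)$. Comparing this with \eqref{TPsi}, we see that
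\begin{equation}\label{unbounded}
\Psi^\#/\lambda\ \text{ is unbounded in }\Omega .
\end{equation}

On the other hand, there is a constant $C_0$ such that
\begin{equation}\label{near}
\Psi^\#(z)\le C_0\lambda(z)
\end{equation}
whenever $z\in\Psi^{-1}(Y)\setminus E$ lies in a regular island $V$ which meets $E$. Indeed, the three points of $\Psi^{-1}(Y)$ in a cell belong to $E$ either all together or not at all. So $V$ contains two distinct points $z_1,z_2\in E$. By \eqref{chi}, the points $z,z_1,z_2$ are images under $\chi$ of points from a fixed finite subset of $\DD$. Koebe's distortion theorem shows that $|z_1-z_2|$, $|z-z_1|$ and $1/\Psi^\#(z)$ are all comparable with $|\chi'(0)|$, with constants independent of $V$. Now $\lambda$ is at least the hyperbolic density of $\CC\setminus\{z_1,z_2\}$, and \eqref{near} follows.

\smallskip\noindent\emph{Step 4: rescaling $\Psi$.}
By \eqref{unbounded} there are universal covering maps $\pi_m:\DD\to\Omega$ with $(\Psi\circ\pi_m)^\#(0)\to\infty$. Lemma \ref{lem:zalcman} gives $w_m\to0$ and $\rho_m\to0$ such that, with $\tau_m(\zeta)=\pi_m(w_m+\rho_m\zeta)$,
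$$\psi_m:=\Psi\circ\tau_m\to\psi$$
locally uniformly in $\CC$. Here $\psi$ is non-constant and $\psi^\#\le1$. Each $\tau_m$ is a covering map from a large disc onto $\Omega$, and
\begin{equation}\label{shrink}
\lambda(\tau_m)\,|\tau_m'|\to0\quad\text{locally uniformly in }\CC .
\end{equation}

\smallskip\noindent\textbf{Claim.} \emph{Let $U$ be a component of $\psi^{-1}(B_j)$. Then the following hold.}
\begin{itemize}
\item[(i)] \emph{There are regular islands $V_m$ over $B_j$ such that each compact subset of $U$ is mapped by $\tau_m$ into $V_m$ for all large $m$.}
\item[(ii)] \emph{There is a conformal map $\kappa:\DD\to U$ with $M_j\circ\psi\circ\kappa(w)=w^d$, where $d\in\{1,n_j-1\}$. If $d=n_j-1$, then along a subsequence $F_j\circ\tau_m$ has zeros tending to $\kappa(0)$.}
\end{itemize}

Suppose first that $U$ contains a point $\zeta_0$ with $\psi(\zeta_0)\in Y$. By Hurwitz's theorem there are $\zeta_m\to\zeta_0$ with $\psi_m(\zeta_m)=\psi(\zeta_0)$. The point $\tau_m(\zeta_m)$ belongs to $\Psi^{-1}(Y)\setminus E$, so it lies in a regular island $V_m$ over $B_j$. Any compact subset of $U$ is contained in a connected compact subset of $U$ which is a neighbourhood of $\zeta_0$. For large $m$ the latter set is mapped by $\psi_m$ into $B_j$, and hence by $\tau_m$ into $V_m$. This proves (i).

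By (i) and \eqref{chi}, $\psi_m$ has no critical points near $\zeta_0$. Hence $\psi'(\zeta_0)\ne0$. Together with \eqref{shrink}, this shows that $\Psi^\#/\lambda\to\infty$ along the points $\tau_m(\zeta_m)$. By \eqref{near}, $V_m\subset\Omega$ for large $m$.

Let $\chi_m:\DD\to V_m$ be as in \eqref{chi}. Along a subsequence, the degree $d$ and the point $w^*=\chi_m^{-1}(\tau_m(\zeta_m))$ do not depend on $m$. Since $\tau_m$ is a covering map, $\chi_m$ lifts to a univalent map $\kappa_m:\DD\to\CC$ with $\tau_m\circ\kappa_m=\chi_m$ and $\kappa_m(w^*)=\zeta_m$. We have
$$M_j\circ\psi_m\circ\kappa_m(w)=w^d .$$
Differentiating at $w^*$, we see that $\kappa_m'(w^*)$ has a finite non-zero limit. So a subsequence of $\kappa_m$ converges to a univalent map $\kappa$ with $M_j\circ\psi\circ\kappa(w)=w^d$. This identity shows that the open set $\kappa(\DD)\subset U$ is relatively closed in $U$, and so it equals $U$. If $d=n_j-1$, then $F_j\circ\tau_m$ vanishes at $\kappa_m(0)$. This proves (ii).

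It remains to show that every component of each $\psi^{-1}(B_j)$ meets $\psi^{-1}(Y)$. By Picard's theorem at least one does. Suppose that a component $U$ over $B_j$ does, and that $U$ meets a component $U'$ over $B_l$, $l\ne j$, at a point $\zeta$. Join $\psi(\zeta)$ to a point of $Y$ by a path in the connected set $B_j\cap B_l$. By (ii) this path lifts to a path in $U$ starting at $\zeta$. The lift stays in $U'$, so $U'$ meets $\psi^{-1}(Y)$ as well. The components form an open cover of the connected plane, and the Claim follows.

\smallskip
We deduce that
\begin{equation}\label{three}
\text{for each $j$, some component of $\psi^{-1}(B_j)$ has degree $d=n_j-1$.}
\end{equation}
Suppose that this fails for some $j$. By (ii), $\psi$ then restricts to a connected unbranched covering of the sphere punctured at the two points $e_l$, $l\ne j$. This covering is not the universal one, because by (ii) a power of a small loop about $e_l$ lifts to a closed loop. So it has finite degree, and $\psi$ is rational. But $\psi(\infty)$ lies in one of the discs $B_1,B_2,B_3$, and (ii) fails for the component over that disc which contains all large $\zeta$. This proves \eqref{three}.

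\smallskip\noindent\emph{Step 5: the limit of the solution.}
Put $\bF_m=\bF\circ\tau_m$. By (i), the triple $\bF_m$ is holomorphic and admissible in any given disc for all large $m$.

Choose $\theta<1$ such that the sets $\{|M_j|<\theta\}$ still cover the sphere. Since $\psi^\#\le1$, there is $\eta>0$ such that, for every $\zeta\in\CC$, the image under $\psi$ of the closed disc $\overline{D(\zeta,\eta)}$ lies in one of these sets. By (i), for large $m$ we can write
$$\bF_m=(\bF\circ\chi_m)\circ\omega_m\quad\text{in }D(\zeta,\eta).$$
Here $\chi_m$ parametrizes a regular island as in \eqref{chi}, and $\omega_m=\chi_m^{-1}\circ\tau_m$ satisfies $|\omega_m|^d<\theta$. Only finitely many pairs $(j,d)$ occur. Lemma \ref{lem:island}, Marty's criterion and Cauchy's estimate for $\omega_m'$ therefore give
$$[\bF_m]^\#\le C_1\quad\text{in }D(\zeta,\eta/2)$$
for all large $m$, with $C_1$ independent of $\zeta$.

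Hence a subsequence of $[\bF_m]$ converges locally uniformly in $\CC$ to a curve $\bc$ with $\bc^\#\le C_1$. The proof of the Claim applies to this subsequence. By \eqref{three} and (ii), the curve $\bc$ meets each of the lines $\ell_1,\ell_2,\ell_3$. These lines have no common point, so $\bc$ is non-constant.

By Lemma \ref{lem:limit}, $\bF_m$ converges to an admissible triple $\bH$ in $\CC$, and $[\bH]=\bc$. The identity $F_1'+\Psi F_2'=0$ gives in the limit
$$H_1'+\psi H_2'=0 .$$
As $\psi$ is non-constant, Lemma \ref{lem:dependent} shows that $H_1,H_2,H_3$ are linearly independent. Since $\bH$ is admissible, $H_j=h_j^{n_j}$ with $h_j$ entire. This contradicts Theorem \ref{thm:model} and completes the proof. \qed

\section{Proofs of Theorem \ref{thm:six} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm:six}]
Take $n_1=n_2=n_3=6$. If $f,g,h$ are polynomials, then the curve $(f^6:g^6:h^6)$ has bounded derivative, and Theorem \ref{thm:model} applies. Otherwise Theorem \ref{thm:main} applies with $a_j=1$. In both cases $f^6,g^6,h^6$ are linearly dependent, and the assertion follows from Lemma \ref{lem:dependent}.
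\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that $f^6+g^6+h^6=z$. We first show that the three powers are linearly dependent. If one of $f,g,h$ is transcendental, this follows from Theorem \ref{thm:main} with $a_j=1/z$.

Let $f,g,h$ be non-zero polynomials. The two largest degrees are equal, so we may assume that $k=\deg f\le\deg g=\deg h=d$. The Wronskian of $f^6,g^6,h^6$ equals that of $f^6,g^6,z$, and so its degree is at most $6k+6d-2$. It is divisible by $(fgh)^4$, which has degree $4k+8d\ge6k+6d$. Hence it vanishes identically.

After renaming the functions, we therefore have $\alpha f^6+\beta g^6=z$ with constants $\alpha,\beta$. Since $z$ is not the sixth power of an entire function, $\alpha\beta fg\not\equiv0$ and $f/g$ is non-constant. The left side is a product of six pairwise independent linear forms in $f$ and $g$. Five of these factors have no zeros, so $f/g$ omits five values. This contradicts Picard's theorem.
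\end{proof}

\end{document}
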